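# Inflation is injective in bounded cohomology, and the free group is universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every surjective group homomorphism induces an isometric split injection on bounded cohomology in all degrees. We deduce that the bounded cohomology algebra of every countable group is a quotient of that of the free group $F_2$, and of that of any acylindrically hyperbolic group. In particular, $H^n_b(F_2;\mathbb R)$ is infinite-dimensional for every $n\ge2$, and there are non-zero cup products of arbitrary length. We also show that homomorphisms with dense image in a connected Lie group are isometrically injective on continuous bounded cohomology, and that no group has finite non-zero bounded cohomological dimension. The main observation is that every group extension splits in the convolution semigroup of finitely additive probability measures.

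## 1. Introduction

Groups are discrete unless stated otherwise. We write $H^n_b(G)$ for bounded cohomology with trivial real coefficients, and $\overline H{}^n_b(G)$ for its quotient by the classes of seminorm zero. A *Banach module* is a Banach space with a linear isometric action. A *dual module* is the dual of a Banach module.

Li [Li] introduced the bounded cohomology $H^*_{\mathcal F,b}(\Gamma;V)$ of a group relative to a family $\mathcal F$ of subgroups. He proved that the canonical map $H^*_{\mathcal F,b}(\Gamma;V)\to H^*_b(\Gamma;V)$ is an isomorphism for all dual modules exactly when $\mathcal F$ consists of amenable groups. For the family $\mathcal F\langle N\rangle$ of subgroups of a normal subgroup $N$, and real coefficients, this map is the inflation
$$H^*_b(\Gamma/N)\longrightarrow H^*_b(\Gamma).$$
We show that inflation is injective and isometric with no hypothesis on $N$. This settles several basic problems of the subject.

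### What was known

**Inflation.** Inflation is an isometric isomorphism if $N$ is amenable [Gr], and an isomorphism if $N$ is boundedly acyclic [MR]. For arbitrary $N$ it is injective in degree 2, by Bouarich [Bo1]; see also [Bo2]. Injectivity in all degrees is recorded as a well-known open question in [MR, Example 4.1.2]. Even whether quotients of boundedly acyclic groups are boundedly acyclic is listed as open in [FLM2].

**Free groups.** The space $H^n_b(F_2)$ is infinite-dimensional for $n=2$ (Brooks [Br]) and $n=3$ (Soma [So1]). The same holds for all acylindrically hyperbolic groups [HO, FPS]. Whether $H^n_b(F_2)$ vanishes for $n\ge4$ is a long-standing problem. For its status in late 2026, see [Bra], and [BF] for surface groups. (Non-vanishing in degree 4 was announced in the 2025 preprint [Ka]. The later papers just cited still treat this degree as open, and we do not use that preprint.) Many cup products in $H^*_b(F_2)$ have been shown to vanish [BM1, He, AB, BF].

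**Dense representations.** Farre [Fa] proved that the degree-3 volume and Borel classes of a dense representation into $\mathrm{PSL}_m(\mathbb C)$ have maximal seminorm. For volume classes in dimensions at least 4 he obtained a conditional result.

**Dimension.** Let $\operatorname{cd}_bG$ be the supremum of the $n$ such that $H^n_b(G;V)\neq0$ for some Banach module $V$. Monod [Mo2, §5] showed, using the Gaboriau–Lyons theorem, that $\operatorname{cd}_bG\ge3$ for non-amenable $G$. It was not known whether this dimension, or its analogue for dual modules, can be finite and non-zero [FLM1, Appendix A].

### New results

**Theorem A.** *Let $\pi:\Gamma\to G$ be a surjective homomorphism and $V$ a dual $G$-module. Then $\pi^*:C^*_b(G;V)\to C^*_b(\Gamma;V)$ has a left inverse $T$ that is a cochain map of norm at most one. For $V=\mathbb R$, the map $T$ preserves cup products. In particular,*
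$$\pi^*:H^n_b(G;V)\longrightarrow H^n_b(\Gamma;V)$$
*is split injective and isometric for every $n\geq0$.*

**Theorem B.** *Let $\Gamma$ be an acylindrically hyperbolic group, for example a non-abelian free group or a hyperbolic surface group.*

1. *For every countable group $G$ there is a surjective, seminorm non-increasing homomorphism of graded algebras $H^*_b(\Gamma)\to H^*_b(G)$. For $\Gamma=F_2$ it has a linear right inverse of norm at most $3$ in each degree $n\ge3$.*
2. *For every $n\ge2$, the dimension of $\overline H{}^n_b(\Gamma)$ is at least the continuum.*
3. *For all $n_1,\dots,n_k\ge2$ there are classes $\alpha_i\in H^{n_i}_b(\Gamma)$ with $\alpha_1\cup\dots\cup\alpha_k\ne0$. There is a class in $H^2_b(\Gamma)$ all of whose powers are non-zero.*

We also show that the seminorm on $H^n_b(F_2)$ is not a norm for any $n\ge3$ (Proposition 4.3).

**Theorem C.** *Let $G$ be a connected Lie group, or a locally compact second countable group containing a lattice. If $\rho:\Gamma\to G$ has dense image, then $\rho^*:H^n_{cb}(G)\to H^n_b(\Gamma)$ is injective and isometric for every $n$.*

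Here $H^*_{cb}$ is continuous bounded cohomology. For example, for every $n\ge 2$ the volume class of every dense representation into $\mathrm{Isom}^+(\mathbb H^n)$ is non-zero and has maximal seminorm.

**Theorem D.** *Every non-amenable group $G$ has a dual module $V$ such that $H^n_b(G;V)\neq0$ for all $n\ge2$. Every infinite group $G$ has $\operatorname{cd}_bG=\infty$.*

Johnson's characterization of amenability [Jo] therefore holds in each single degree: for any fixed $n\ge1$, a group $G$ is amenable if and only if $H^n_b(G;V)=0$ for all dual modules $V$.

## 2. Every extension splits in the semigroup of means

A *mean* on a group $\Gamma$ is a positive linear functional $\mu$ on $\ell^\infty(\Gamma)$ with $\mu(1)=1$. We write $\mu(f)=\int d\mu(x)\,f(x)$ and $\mu(A)=\mu(1_A)$. The set $M(\Gamma)$ of means is convex and weak-\* compact.

Iterated integrals are evaluated from right to left. Fubini's theorem fails for means, and we never interchange two of these integrals.

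The convolution $\mu\nu$ of two means is defined by
$$(\mu\nu)(f)=\int d\mu(x)\int d\nu(y)\,f(xy).\tag{1}$$
It is associative, since both $(\lambda\mu)\nu$ and $\lambda(\mu\nu)$ send $f$ to $\int d\lambda(x)\int d\mu(y)\int d\nu(z)\,f(xyz)$. For fixed $\nu$, the map $\mu\mapsto\mu\nu$ is affine and weak-\* continuous, since (1) evaluates $\mu$ on a bounded function that does not depend on $\mu$. We do not need continuity in $\nu$.

The following lemma is a known property of compact convex semigroups. It underlies Hamana's theory of injective envelopes, and versions of it appear in [Ma] and [CG]. We include the proof.

**Lemma 2.1.** *Let $S\subset M(\Gamma)$ be a non-empty closed convex subsemigroup. There is $e\in S$ such that $ee=e$ and $ese=e$ for every $s\in S$.*

*Proof.* Consider the non-empty closed convex sets $L\subset S$ with $SL\subset L$. By compactness and Zorn's lemma there is a minimal one, $L$.

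Fix $x\in L$. The map $y\mapsto yx$ is a continuous affine self-map of $L$. By the Markov–Kakutani fixed point theorem, the set
$$L_x=\{y\in L: yx=y\}$$
is non-empty. It is closed and convex. It satisfies $SL_x\subset L_x$, because $(sy)x=s(yx)=sy$. By minimality, $L_x=L$.

Thus $yx=y$ for all $x,y\in L$. Take any $e\in L$. Then $ee=e$. For $s\in S$ we have $se\in L$, and hence $e(se)=e$. ∎

We treat surjective and dense homomorphisms together. Let $G$ be a topological group and $\rho:\Gamma\to G$ a homomorphism with dense image. For $g\in G$ put
$$M_g=\{\mu\in M(\Gamma):\ \mu(\rho^{-1}U)=1\text{ for every neighbourhood }U\text{ of }g\}.$$
If $G$ is discrete, then $\rho$ is surjective and $M_g$ is the set of means supported on the fibre $\rho^{-1}(g)$.

**Proposition 2.2.** *There are means $\sigma_g\in M_g$, for $g\in G$, such that*
$$\sigma_g\,\sigma_h=\sigma_{gh}\qquad\text{for all }g,h\in G.$$

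*Proof.* For each neighbourhood $U$ of $g$, the set $\{\mu:\mu(\rho^{-1}U)=1\}$ is closed and convex. By density, any finitely many of these sets contain a common point mass. So $M_g$ is closed, convex and non-empty.

Next, $M_gM_h\subset M_{gh}$. Let $\mu\in M_g$ and $\nu\in M_h$, and let $U$ be a neighbourhood of $gh$. Choose neighbourhoods $U'$ of $g$ and $U''$ of $h$ with $U'U''\subset U$. For every $x\in\rho^{-1}U'$ we have $\int d\nu(y)\,1_{\rho^{-1}U}(xy)=1$. Hence $(\mu\nu)(\rho^{-1}U)=1$.

In particular, $M_1$ is a subsemigroup. Choose $e\in M_1$ as in Lemma 2.1.

We claim that $e\mu e$ is the same for all $\mu\in M_g$. Let $\mu,\mu'\in M_g$ and pick $\nu\in M_{g^{-1}}$. Both $\nu e\mu'$ and $\mu e\nu$ belong to $M_1$, so $e\nu e\mu'e=e=e\mu e\nu e$. Therefore
$$e\mu e=e\mu\,(e\nu e\mu'e)=(e\mu e\nu e)\,\mu'e=e\mu'e .$$

Define $\sigma_g=e\mu e\in M_g$, for any $\mu\in M_g$. If $\mu\in M_g$ and $\nu\in M_h$, then $\mu e\nu\in M_{gh}$, and so $\sigma_g\sigma_h=e(\mu e\nu)e=\sigma_{gh}$. ∎

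## 3. Proofs of Theorems A and C

We use the inhomogeneous complex $C^n_b(\Gamma;V)=\ell^\infty(\Gamma^n,V)$, with differential
$$\begin{aligned}\delta f(x_1,\dots,x_{n+1})={}&x_1f(x_2,\dots,x_{n+1})+\sum_{i=1}^n(-1)^if(x_1,\dots,x_ix_{i+1},\dots,x_{n+1})\\&+(-1)^{n+1}f(x_1,\dots,x_n).\end{aligned}$$
For real coefficients the cup product is
$$(f\cup f')(x_1,\dots,x_{p+q})=f(x_1,\dots,x_p)\,f'(x_{p+1},\dots,x_{p+q}).$$

Let $V=W^*$ be a dual module. A bounded function $f:\Gamma\to V$ is integrated against a mean by the rule
$$\Big\langle\int d\mu(x)f(x),\,w\Big\rangle=\int d\mu(x)\,\langle f(x),w\rangle\qquad(w\in W).$$
This integral is linear, has norm at most one, and fixes constants. It commutes with adjoint operators, and hence with the group action. Formula (1) remains valid for $V$-valued $f$.

Keep $\rho$ and $\sigma$ as in Proposition 2.2, and let $G_d$ be $G$ with the discrete topology. Assume that either $G$ is discrete and $V$ is a dual $G$-module, or $G$ is arbitrary and $V=\mathbb R$. Let $\Gamma$ act on $V$ through $\rho$. Since $\sigma_g\in M_g$, every bounded continuous function $u:G\to V$ satisfies
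$$\int d\sigma_g(x)\,u(\rho x)=u(g).\tag{2}$$

Define $T:C^n_b(\Gamma;V)\to C^n_b(G_d;V)$ by
$$Tf(g_1,\dots,g_n)=\int d\sigma_{g_1}(x_1)\cdots\int d\sigma_{g_n}(x_n)\ f(x_1,\dots,x_n).$$
In degree zero, $T$ is the identity. Clearly $\|T\|\le1$.

**Proposition 3.1.** *We have $T\delta=\delta T$, and $T\rho^*c=c$ for every bounded continuous $c:G^n\to V$. For $V=\mathbb R$ we have $T(f\cup f')=Tf\cup Tf'$.*

*Proof.* We compute $T\delta f(g_1,\dots,g_{n+1})$ term by term.

*First term.* The action of $\rho(x_1)$ commutes with the integrals over $x_{n+1},\dots,x_2$. By (2), the term becomes
$$\int d\sigma_{g_1}(x_1)\ \rho(x_1)\,Tf(g_2,\dots,g_{n+1})=g_1\,Tf(g_2,\dots,g_{n+1}).$$

*The term with $x_ix_{i+1}$.* Integrating over $x_{n+1},\dots,x_{i+2}$ gives $\phi(x_1,\dots,x_{i-1},x_ix_{i+1})$, where
$$\phi(x_1,\dots,x_{i-1},y)=\int d\sigma_{g_{i+2}}(x_{i+2})\cdots\int d\sigma_{g_{n+1}}(x_{n+1})\,f(x_1,\dots,x_{i-1},y,x_{i+2},\dots,x_{n+1}).$$
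The next two integrals are adjacent and in the order required by (1). By Proposition 2.2,
$$\int d\sigma_{g_i}(x_i)\int d\sigma_{g_{i+1}}(x_{i+1})\,\phi(\dots,x_ix_{i+1})=\int d\sigma_{g_ig_{i+1}}(y)\,\phi(\dots,y).$$
The remaining integrals then give $Tf(g_1,\dots,g_ig_{i+1},\dots,g_{n+1})$.

*Last term.* It does not depend on $x_{n+1}$, so it gives $Tf(g_1,\dots,g_n)$.

This proves $T\delta=\delta T$. The identity $T\rho^*c=c$ follows by applying (2) to $x_n,x_{n-1},\dots,x_1$ in turn.

For the cup product, $f(x_1,\dots,x_p)$ is a constant for the $q$ innermost integrals. These produce the factor $Tf'(g_{p+1},\dots,g_{p+q})$, which is a constant for the remaining $p$ integrals. ∎

**Proof of Theorem A.** Apply Proposition 3.1 with $G$ discrete and $\rho=\pi$. On cohomology we get $\|\alpha\|=\|T\pi^*\alpha\|\le\|\pi^*\alpha\|\le\|\alpha\|$. ∎

**Proof of Theorem C.** Suppose that $\Lambda<G$ is a lattice. The restriction $H^n_{cb}(G)\to H^n_b(\Lambda)$ is injective and isometric [Mo1, §8.6]. By Proposition 3.1 it equals the composite
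$$H^n_{cb}(G)\xrightarrow{\ \rho^*\ }H^n_b(\Gamma)\xrightarrow{\ T\ }H^n_b(G_d)\xrightarrow{\ \mathrm{res}\ }H^n_b(\Lambda).$$
None of these maps increases seminorms, so $\rho^*$ is injective and isometric.

Now let $G$ be a connected Lie group, and let $q:G\to G'$ be the quotient by its amenable radical. The map $q^*$ is an isometric isomorphism on $H^*_{cb}$ [Mo1, §8.5]. The group $G'$ is connected and semisimple with trivial centre, so it contains a lattice [Bor]. Apply the first case to $q\rho$. ∎

**Corollary 3.2.** *Let $N$ be a normal subgroup of $\Gamma$.*

1. *If $H^n_b(\Gamma)=0$, then $H^n_b(\Gamma/N)=0$. In particular, quotients of boundedly acyclic groups are boundedly acyclic.*
2. *For every family $\mathcal F\subset\mathcal F\langle N\rangle$ and every dual $\Gamma/N$-module $V$, Li's canonical map $H^n_{\mathcal F\langle N\rangle,b}(\Gamma;V)\to H^n_{\mathcal F,b}(\Gamma;V)$ is split injective.*
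3. *If $\Gamma$ is countable, the following sequence is exact:*
$$0\to H^2_b(\Gamma/N)\to H^2_b(\Gamma)\to H^2_b(N)^\Gamma\to0 .$$

*Proof.* Part 1 is immediate.

For part 2, compose with the canonical map to $H^n_b(\Gamma;V)$. The composite is induced by the $\Gamma$-map $E\Gamma\to E(\Gamma/N)$. Under the identification $H^n_{\mathcal F\langle N\rangle,b}(\Gamma;V)\cong H^n_b(\Gamma/N;V)$ of [Li, §3], it is therefore inflation.

For part 3, use the exact sequence [Mo1, Theorem 12.4.2]
$$0\to H^2_b(\Gamma/N)\to H^2_b(\Gamma)\to H^2_b(N)^\Gamma\to H^3_b(\Gamma/N)\to H^3_b(\Gamma).$$
Its last map is injective by Theorem A. ∎

## 4. Free groups and acylindrically hyperbolic groups

Every countable group is a quotient of a free group of countable rank, so Theorem A already shows that the latter is universal. To pass to $F_2$ we extend cocycles from a subgroup of infinite rank. The construction is an elementary instance of the method of summing over cosets used in [HO, FPS].

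We use the standard fact that bounded cohomology is computed isometrically by invariant alternating homogeneous cochains (see [FPS, §1]).

**Proposition 4.1.** *The group $F=\langle a,b\rangle$ has a free subgroup $H$ of countably infinite rank such that the restriction $H^n_b(F)\to H^n_b(H)$ is surjective for all $n$. For $n\ge3$ it has a linear right inverse of norm at most $3$.*

*Proof.* Let $X$ be the tree obtained from the Cayley tree of $F$ by collapsing all $a$-edges. Its vertex set is $F/\langle a\rangle$. The neighbours of $v=\langle a\rangle$ are the vertices $a^jb^{\pm1}v$, for $j\in\mathbb Z$. We say that the edges from $v$ to $a^jb^{\pm1}v$ have *position* $j$. The element $a^k$ shifts positions by $k$.

Let $H$ be generated by the elements
$$h_i=a^{4^i}\,b\,a^{-2\cdot4^i}\qquad(i\ge1).$$
The vertices $h_iv$ and $h_i^{-1}v$ are adjacent to $v$, along edges of positions $4^i$ and $2\cdot4^i$. These positions are pairwise distinct. So the equivariant map to $X$ from the Cayley tree of the abstract free group on the $h_i$ is locally injective, hence injective. Thus $H$ is free on the $h_i$, and it acts simply transitively on the vertices of a subtree $Y\ni v$. The edges of $Y$ at $v$ have distinct positions, all powers of $2$.

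*Claim: if $g\notin H$, then $Y\cap gY$ contains at most one edge.*

Otherwise this subtree contains two edges at a common vertex $hv=gh'v$, with $h,h'\in H$. Then $h^{-1}gh'=a^k$ for some $k\ne0$, and $Y\cap a^kY$ contains two edges at $v$. This writes $k$ as a difference of two powers of $2$ in two different ways, which is impossible. The claim follows.

For a vertex $x$ of $X$, define $r(x)\in H$ so that $r(x)v$ is the vertex of $Y$ nearest to $x$. The map $r$ is $H$-equivariant. Let $n\ge2$, and let $c:H^{n+1}\to\mathbb R$ be bounded, alternating and $H$-invariant. Put
$$\Theta c(f_0,\dots,f_n)=\sum_{gH\in F/H}c\big(r(g^{-1}f_0v),\dots,r(g^{-1}f_nv)\big).$$
Each term is independent of the representative $g$.

*At most three terms are non-zero.* Write $x_i=f_iv$, and let $m$ be the median of $x_0,x_1,x_2$. If the term of $gH$ is non-zero, the projections $y_0,y_1,y_2$ of these three vertices to $gY$ are pairwise distinct. Then
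$$[x_i,x_j]=[x_i,y_i]\cup[y_i,y_j]\cup[y_j,x_j]\qquad(0\le i<j\le 2),$$
so $m$ is also the median of $y_0,y_1,y_2$. At least two of the $y_i$ differ from $m$. Hence $gY$ contains the initial edges of at least two of the three segments $[m,x_i]$. There are at most three such pairs of edges, and by the claim each pair determines $gH$.

Thus $\Theta c$ is an $F$-invariant alternating cochain with $\|\Theta c\|\le3\|c\|$. Term by term, $\delta\Theta c=\Theta\delta c$.

If $g\notin H$, the projection of $Y$ to $gY$ is either $Y\cap gY$ or a single vertex. It therefore has at most two vertices. So when all $f_i$ lie in $H$, only the coset $H$ contributes, and $\Theta c$ restricts to $c$.

This proves surjectivity for $n\ge2$. For $n\ge3$ the map $\Theta$ is also defined in degree $n-1$, so it preserves coboundaries and induces a right inverse on cohomology. Finally, every group has $H^0_b=\mathbb R$ and $H^1_b=0$. ∎

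**Proof of Theorem B.** *Part 1.* We use two published results.

- An acylindrically hyperbolic group $\Gamma$ contains a hyperbolically embedded subgroup $F\times K$, with $F\cong F_2$ and $K$ finite ([DGO, Theorem 6.14] and [Os]).
- If $P$ is hyperbolically embedded in $\Gamma$ and $n\ge2$, every class in the kernel of $H^n_b(P)\to H^n(P;\mathbb R)$ is the restriction of a class in $H^n_b(\Gamma)$ [FPS, Corollary 2].

We have $H^n(F\times K;\mathbb R)=0$ for $n\ge2$, and $F$ is a retract of $F\times K$. So the restriction $H^*_b(\Gamma)\to H^*_b(F)$ is surjective. For $\Gamma=F_2$ we take $F=\Gamma$ and need neither result.

Let $H<F$ be as in Proposition 4.1, and choose a surjection $\pi:H\to G$. Each map in
$$H^*_b(\Gamma)\xrightarrow{\ \mathrm{res}\ }H^*_b(F)\xrightarrow{\ \mathrm{res}\ }H^*_b(H)\xrightarrow{\ T\ }H^*_b(G)$$
is a surjective, seminorm non-increasing algebra homomorphism. For $\Gamma=F$ and $n\ge3$, a right inverse is $\Theta\pi^*$.

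By part 1, it suffices to realize each assertion of parts 2 and 3 in some countable group $G$. For $n\ge2$, let $\Lambda_n$ be the fundamental group of a closed oriented hyperbolic $n$-manifold [Bor]. The signed volume of geodesic simplices gives a bounded inhomogeneous $n$-cocycle $\omega_n$ on $\Lambda_n$. It satisfies $\omega_n(1,\dots,1)=0$ and pairs non-trivially with the fundamental class [Gr].

*Part 2.* Let $G=\bigoplus_{i\ge1}\Lambda_n$, with projections $p_i$. For $t\in\ell^1(\mathbb N)$, the bounded cocycle $\sum_it_i\,p_i^*\omega_n$ restricts to $t_i\omega_n$ on the $i$-th summand. A class of seminorm zero vanishes on all homology classes. Hence we obtain a linear injection $\ell^1(\mathbb N)\to\overline H{}^n_b(G)$.

*Part 3.* On $G=\Lambda_{n_1}\times\dots\times\Lambda_{n_k}$, the product of the classes $[p_i^*\omega_{n_i}]$ is non-zero already in ordinary cohomology, by the Künneth formula.

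On $G=\bigoplus_{i\ge1}\Lambda_2$, let $\alpha=[\sum_i2^{-i}p_i^*\omega_2]$. The image of $\alpha^k$ in $H^{2k}(\Lambda_2^k;\mathbb R)$ is $k!\prod_{i=1}^k2^{-i}[p_i^*\omega_2]$, which is non-zero. ∎

**Example 4.2.** Let $p,q:F_4=F_2*F_2\to F_2$ be the retractions onto the two free factors. Then
$$p^*\alpha\cup q^*\beta\ne0\ \text{ in }H^4_b(F_4)\qquad\text{for all non-zero }\alpha,\beta\in H^2_b(F_2).$$
Taking Brooks classes for $\alpha$ and $\beta$ gives explicit non-trivial bounded 4-cocycles on a free group.

To see this, note that $\delta f(g,g)=2f(g)-f(g^2)$ gives $\|\delta f\|\ge\|f\|$ on $C^1_b(F_2)$. By the closed range theorem, the bounded 2-coboundaries form the annihilator of the $\ell^1$-cycles. So $\alpha$ and $\beta$ pair non-trivially with $\ell^1$-cycles $z$ and $z'$. The cross product $\alpha\times\beta$ pairs non-trivially with the shuffle product of $z$ and $z'$, so it is non-zero in $H^4_b(F_2\times F_2)$. Now apply Theorem A to the surjection $(p,q):F_4\to F_2\times F_2$.

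The next statement is due to Soma [So2] for $n=3$.

**Proposition 4.3.** *For every $n\ge3$, the space $H^n_b(F_2)$ contains non-zero classes of seminorm zero.*

*Proof.* A tuple of vertices of the Cayley tree is *aligned* if it lies on a geodesic. Let $\mathcal A^*$ be the complex of bounded invariant alternating functions on aligned tuples. Bucher and Monod [BM1, BM2] proved that restriction to aligned tuples induces an isomorphism $H^*_b(F_2)\cong H^*(\mathcal A)$. By the open mapping theorem it is a homeomorphism. So it suffices to show that $\delta\mathcal A^{n-1}$ is not closed.

Let $f$ be an invariant alternating function on aligned $(k+1)$-tuples, possibly unbounded, with $k\ge2$. Given such a tuple $x$, choose a bi-infinite geodesic containing it. Partition the geodesic into blocks $P$ of $R$ consecutive vertices, choosing uniformly among the $R$ ways to do so. With $r_P$ the projection to $P$, put
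$$A_Rf(x)=\mathbb E\sum_Pf(r_Px_0,\dots,r_Px_k).$$
Only the induced partition of the convex hull of $x$ matters. Hence $A_Rf$ is well defined, invariant and alternating, and $\delta A_Rf=A_R\delta f$.

A block can contribute only if it contains the second point of $x$ along the geodesic, so at most one block contributes. It follows that $\|A_Rf\|\le\|f\|$. It also follows that $A_Rf$ is always bounded, because there are finitely many orbits of tuples of diameter less than $R$. Finally, $A_Rf\to f$ pointwise as $R\to\infty$.

By Theorem B there is a bounded alternating $n$-cocycle on $F_2$ whose restriction $c\in\mathcal A^n$ is not in $\delta\mathcal A^{n-1}$. Since $H^n(F_2;\mathbb R)=0$, we can write $c=\delta f$ with $f$ invariant and alternating but unbounded. As $n-1\ge2$, we get $A_Rc=\delta A_Rf\in\delta\mathcal A^{n-1}$.

If $\delta\mathcal A^{n-1}$ were closed, the open mapping theorem would give primitives of the $A_Rc$ that are bounded uniformly in $R$. A pointwise subsequential limit would be a bounded primitive of $c$, a contradiction. ∎

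## 5. Proof of Theorem D

In this section all cochains are homogeneous.

### Non-amenable groups

We combine Theorem B with the induction method of Monod and Shalom, as in [Mo2, §5].

A non-amenable group $G$ has a countable non-amenable subgroup $G_0$. The Eckmann–Shapiro isomorphism
$$H^n_b(G_0;V)\cong H^n_b\big(G;\ell^\infty(G,V)^{G_0}\big)$$
turns dual coefficients into dual coefficients. So we may assume that $G$ is countable.

By Gaboriau and Lyons [GL], there are essentially free measure-preserving actions of $G$ and of $F=F_2$ on a standard probability space $X$, with $Fx\subset Gx$ almost everywhere. Discard a null set so that these properties hold everywhere. Define $\kappa(f,x)\in G$ by $fx=\kappa(f,x)x$. On $\Omega=G\times X$ we have commuting measure-preserving actions
$$g(k,x)=(gk,x),\qquad f(k,x)=(k\,\kappa(f,x)^{-1},fx).$$

The first coordinate is a $G$-map $\psi:\Omega\to G$, and it is injective on each $F$-orbit. Enumerate $G$, and select in each $F$-orbit the point where $\psi$ is least. This gives a Borel fundamental domain for $F$, and hence a Borel $F$-map $\chi:\Omega\to F$.

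Let $V=L^\infty(\Omega)^F$. It is a weak-\* closed $G$-submodule of $L^\infty(\Omega)$, hence a dual module. Define cochain maps $I:C^*_b(F;\mathbb R)\to C^*_b(G;V)$ and $J:C^*_b(G;V)\to C^*_b(F;\mathbb R)$ by
$$Ic(g_0,\dots,g_n)(\omega)=c\big(\chi(g_0^{-1}\omega),\dots,\chi(g_n^{-1}\omega)\big),$$
$$Ju(f_0,\dots,f_n)=\int_{G\backslash\Omega}u\big(\psi(f_0^{-1}\omega),\dots,\psi(f_n^{-1}\omega)\big)(\omega)\,d\omega.$$
The integrand is $G$-invariant. The cochain $Ju$ is $F$-invariant because $F$ preserves the probability measure on $G\backslash\Omega=X$.

Put $\tau_\omega(f)=\chi\big(\psi(f^{-1}\omega)^{-1}\omega\big)$. Then $\tau_{g\omega}=\tau_\omega$ and $\tau_{f'\omega}(f'f)=f'\tau_\omega(f)$, and
$$JIc(f_0,\dots,f_n)=\int_{G\backslash\Omega}c(\tau_\omega f_0,\dots,\tau_\omega f_n)\,d\omega .$$
The prism operator
$$Pc(f_0,\dots,f_{n-1})=\sum_{i=0}^{n-1}(-1)^i\int_{G\backslash\Omega}c(f_0,\dots,f_i,\tau_\omega f_i,\dots,\tau_\omega f_{n-1})\,d\omega$$
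preserves bounded invariant cochains and satisfies $\delta P+P\delta=JI-\mathrm{id}$. So $I$ embeds $H^n_b(F_2)$ into $H^n_b(G;V)$ for every $n$. By Theorem B, the latter is non-zero for all $n\ge2$.

### Infinite amenable groups

This case does not use Theorem A. Compare Sheinberg's work [Sh] on the homological dimension of group algebras; we give a direct proof for completeness.

Fix $n\ge1$, and let $Z\subset\ell^1(G^{n+1})$ be the Banach module of $n$-cycles. Write $d_i$ for deletion of the $i$-th entry of a tuple. The map $G^{n+2}\to Z$, $x\mapsto\partial x$, is a bounded equivariant cocycle. We show that its class in $H^{n+1}_b(G;Z)$ is non-zero.

Suppose that $\partial x=\sum_i(-1)^ip(d_ix)$ for a bounded equivariant map $p:G^{n+1}\to Z$. For $z\in G^{n+1}$ and $g\in G$, let $\nu_{n+1}(z;g)$ be the sum of $|p(z)(y)|$ over all tuples $y$ containing $g$. Let $m$ be a left-invariant mean on $G$. Since $G$ is infinite, $m$ vanishes on summable functions. For $k=n,\dots,0$ and $z\in G^k$, define
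$$\nu_k(z;g)=\int dm(y)\,\nu_{k+1}((z,y);g).$$
Each $\nu_k$ is $G$-invariant, and $\sum_g\nu_k(z;g)\le(n+1)\|p\|$. So $\nu_0$ is a constant summable function on $G$, and therefore $\nu_0=0$. For $x=(x_0,\dots,x_k)$ put
$$E_k(x)=\sum_{i=0}^k\nu_k(d_ix;x_i)+\sum_{g\in G}\min_{0\le i\le k}\nu_k(d_ix;g).$$

*Step 1: $E_{n+1}(x)\ge1$ if the entries of $x$ are distinct.* Give $x_i$ the colour $i$. Give every other $g\in G$ a colour $i$ that attains the minimum above. The colouring induces a chain map $\theta$ to the oriented chains of the simplex $\Delta$ on $\{0,\dots,n+1\}$. All $n$-cycles of $\Delta$ are multiples of $\partial\Delta$. So $\theta p(d_ix)=t_i\,\partial\Delta$, with $\sum_i(-1)^it_i=1$. The coefficient of a facet containing the vertex $i$ gives
$$|t_i|\le\sum_{g\text{ of colour }i}\nu_{n+1}(d_ix;g).$$
Summing over $i$ proves Step 1.

*Step 2: $\int dm(y)\,E_k(x,y)\le E_{k-1}(x)$ for $x\in G^k$.* In the first sum, the term $i=k$ is summable in $y$, so it integrates to zero. The other terms integrate to those of $E_{k-1}(x)$. The second sum is dominated termwise by $\nu_k(x;g)$, so it converges uniformly in $y$ and can be integrated termwise. Drop the index $i=k$ from each minimum, and use that the mean of a minimum is at most the minimum of the means. This proves Step 2.

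Finite sets are $m$-null, so the two steps give $E_0\ge1$ by descending induction. But $\nu_0=0$ gives $E_0=0$. This contradiction completes the proof of Theorem D. ∎
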